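# Weak ε-nets for convex sets in high dimension: the exponent is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matoušek proved that weak $\frac1{50}$-nets for convex sets in $\mathbb R^d$ may need $e^{c\sqrt d}$ points, while the known constructions are at least exponential in $d$. We show that for every fixed $\varepsilon\in(0,1)$, every finite set in $\mathbb R^d$ has a weak $\varepsilon$-net of size $\exp(d^{1/2+o(1)})$. The exponent $1/2$ is optimal.

## 1 Introduction

We study how the size of weak $\varepsilon$-nets depends on the dimension. A *weak $\varepsilon$-net* for a finite set $P_0\subset\mathbb R^d$ is a set meeting every convex set that contains at least $\varepsilon|P_0|$ points of $P_0$. Let $N(d,\varepsilon)$ be the least size that suffices for every $P_0$.

Alon, Bárány, Füredi and Kleitman [1] proved that $N(d,\varepsilon)$ is finite. Most later work fixes $d$ and lets $\varepsilon\to0$. In that regime Chazelle et al. [7] obtained the bound $\varepsilon^{-d}$ up to logarithms, and Rubin [20] lowered the exponent to about $d-\frac12$. Bukh, Matoušek and Nivasch [6] gave a superlinear lower bound. Recently Bhore, Browne and Zheng [5] raised it to $\varepsilon^{-\sqrt{d/2}+O(1)}$.

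For fixed $\varepsilon$ and growing $d$, Matoušek [18] showed that $N(d,\frac1{50})\ge ce^{\sqrt{d/2}}$. The same scale $e^{\Theta(\sqrt d)}$ is the number of facets of Nazarov's polytopes with large Gaussian surface area [19]. All published upper bounds known to us are at least exponential in $d$. Our main result shows that Matoušek's exponent is correct.

**Theorem 1.** *For every $\varepsilon\in(0,1)$, every $\gamma>0$ and all $d\ge d_0(\varepsilon,\gamma)$,*
$$2^{(1-\varepsilon)\sqrt d/2-1}\le N(d,\varepsilon)\le\exp\big(d^{1/2+\gamma}\big).$$

The main difficulty is that the hull of a large subset $A$ may be arbitrarily thin, in directions that depend on $A$. After a density increment we work in two coordinate systems. In the first, which is independent of $A$, we guess a point extremely close to the hull. In the second the hull is fat. It differs from the first in only $d^{1/2+o(1)}$ directions and can be taken from a short list.

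Several ideas come from earlier work:

- Density increments at cost $\sqrt d$ appear in Lovett's work on rank [16]. Alman, Patel and Servedio [2] combine this scale with Forster's position [9].
- Our decompositions are related to those of Eldan [8] and Barak, Kothari and Steurer [4].
- Jiang, Lee and Vempala [14] studied central limit theorems for inner products of log-concave vectors.
- We use a Maronna-type scatter matrix [17] and the partition argument of Göös, Pitassi and Watson [11].

Section 2 contains reductions, and Section 3 the probabilistic tools. The upper and lower bounds are proved in Sections 4 and 5. Section 6 contains remarks, and one computation is left to the Appendix.

## 2 Some definitions and lemmas

Fix $\varepsilon$ and an integer $J\ge20$, and put
$$n=d+1,\qquad H=n^{1/(2J)},\qquad s=\sqrt n\,H^7,\qquad \eta=e^{-\log^3n}.$$
We assume that $n$ is large. The constants $C$, and those implicit in $\precsim$ and $o(1)$, depend only on $\varepsilon$ and $J$. The letter $\Lambda$ denotes a quantity $\exp(C\log^2n)$. Both $C$ and $\Lambda$ may grow from line to line.

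Let $B$ be the Euclidean unit ball, and $h_Z$ the support function of $Z$. The ellipsoid $\mathcal E(Q)=Q^{1/2}B$ has gauge $\|x\|_Q$ and support function $|\theta|_Q$. In *$Q$-coordinates* it is the unit ball.

We write $\mu_U$ for $\mu$ conditioned on $U$. A *decomposition* of $\mu$ is a finite mixture $\mu=\mathbb E\mu_\omega$. The $\mu_\omega$ are its *states*, and its *cost* is $\mathbb E\,\mathrm{KL}(\mu_\omega\|\mu)$. With $\mathrm{ent}$ denoting binary entropy, data processing gives
$$\rho(E)\log\frac1{\mu(E)}\le \mathrm{KL}(\rho\|\mu)+\mathrm{ent}(\rho(E)).\tag1$$

We use John's theorem, the matrix Bernstein inequality [21], and the following facts.

- **Forster [9].** Take a finite set of at least $n$ vectors in $\mathbb R^n$, any $n$ of them independent. After an invertible linear map and normalization to unit length, its uniform measure satisfies $\mathbb Exx^T=I/n$.
- **VC-dimension.** Sets defined by $O(1)$ polynomial inequalities of degree at most $\delta$ in $m$ parameters have VC-dimension $O(m\log2\delta)$ [10]. Polytopes with $M$ vertices in $\mathbb R^d$ have VC-dimension at most $8d^2M\log_2M$ [15].
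- **Sampling.** For any probability measure, a class of VC-dimension $v$ has $\zeta$-nets and $\zeta$-approximations of size $(v/\zeta)^{O(1)}$ [13]. Functions bounded by $1$ whose subgraphs have VC-dimension $v$ have $L^2$ covering numbers $\zeta^{-O(v)}$ at scales $\zeta\le\frac12$ [12].
- **Maurey's lemma.** A point in the convex hull of unit vectors is within $m^{-1/2}$ of an average of $m$ of them.

We prove the upper bound in the following form.

**Proposition 2.** *Let $P_0$ be in general position, with $|P_0|>e^{2s}$. Let $\nu_0$ be any distribution on sets $A\subset P_0$ with $|A|\ge\varepsilon|P_0|$. There is a point $y$ such that, with probability at least $e^{-Cs}$, every closed halfspace containing $y$ contains at least $e^{-Cs}|P_0|$ points of $A$.*

**Proof of the upper bound in Theorem 1.** By perturbation and compactness we may assume general position. If $|P_0|\le e^{2s}$, use $P_0$ itself as the net. Otherwise, in each $A$ choose an $e^{-Cs}$-net $T_A\subset A$ for halfspaces, of size $e^{O(s)}$.

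A point as in Proposition 2 lies in $\operatorname{conv}T_A$. By the minimax theorem, some probability measure gives mass at least $e^{-Cs}$ to every $\operatorname{conv}T_A$. These polytopes have VC-dimension $e^{O(s)}$, so $e^{O(s)}$ points pierce them all. Now take $J$ large. □

To prove Proposition 2, choose $P\subset P_0$ and an event $\mathcal A$ maximizing
$$\Pr_{\mu\times\nu}(x\in A)-\frac1s\log\frac{|P_0|}{|P|}-\frac1s\log\frac1{\nu_0(\mathcal A)}.$$
Here $\mu$ is uniform on $P$, and $\nu$ is $\nu_0$ conditioned on $\mathcal A$. Put $\alpha=\Pr_{\mu\times\nu}(x\in A)$. Then $\alpha\ge\varepsilon$, $|P|\ge e^{-s}|P_0|$ and $\nu_0(\mathcal A)\ge e^{-s}$.

From now on $A$ means $A\cap P$. Replace each point $p$ by the vector $(p,1)$ and apply Forster's theorem. Thus $P$ consists of unit vectors and $\mathbb E_\mu xx^T=I/n$.

**Lemma 3.** *For all probability measures $\rho\ll\mu$ and $\rho'\ll\nu$,*
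$$\Pr_{\rho\times\rho'}(x\in A)\le\alpha+\frac2s\big(\mathrm{KL}(\rho\|\mu)+\mathrm{KL}(\rho'\|\nu)+2\big).\tag2$$
*For every decomposition of $\mu$ of cost at most $c$, with $c\ge1$ and $\omega$ independent of $A\sim\nu$,*
$$\mathbb E|\mu_\omega(A)-\alpha|\precsim c/s.\tag3$$

**Proof.** If $\rho,\rho'$ are obtained by conditioning on sets, maximality gives the bound $\alpha+(\mathrm{KL}+\mathrm{KL}')/s$.

A general $\rho=f\mu$ is a mixture of the measures $\mu_{\{f>t\}}$, with mixing density $m(t)=\mu(f>t)$. Comparing $m$ with the density $\frac12\min(1,t^{-2})$ gives $\int m\log(1/m)\le2\mathrm{KL}(\rho\|\mu)+2$. This proves (2).

For fixed $\omega$, condition $\nu$ on $\mu_\omega(A)>\alpha$. Then (2) gives $\mathbb E_A(\mu_\omega(A)-\alpha)_+\le(2\mathrm{KL}(\mu_\omega\|\mu)+5)/s$. Since $\mu_\omega(A)-\alpha$ has mean zero, (3) follows. □

Finally, fix a sample $S$ from $\mu$, of size $n^{O(1)}$. We require it to approximate within $n^{-5}$:

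- the measures of hyperplanes and of differences of two centered ellipsoids;
- the means of $1_{\{x\notin\mathcal E\}}x_ix_j$, uniformly over centered ellipsoids $\mathcal E$, and the means of $x_ix_j$;
- the means of $(Lx)_i(Lx)_j/\max(1,|Lx|^2)$, uniformly over matrices $L$.

Such a sample exists by the facts quoted above.

## 3 Connections to probability

In this section $X$ and $Y$ are independent random vectors of dimension at most $n$, defined on arbitrary finite probability spaces with measures $\mu$ and $\nu$. Let $a_\rho,\Sigma_\rho$ be the mean and covariance of $X$ under $\rho$.

**Definition 4.** $X$ is *$K$-stable* if, for all $\rho\ll\mu$,
$$W_2^2\big(N(a_\rho,\Sigma_\rho),N(a_\mu,\Sigma_\mu)\big)\le K\,\mathrm{KL}(\rho\|\mu),$$
where $W_2$ is the quadratic Wasserstein distance.

Then $LX$ is $K\|L\|^2$-stable for every matrix $L$. If $X$ is isotropic, the left side equals $|a_\rho|^2+\|\Sigma_\rho^{1/2}-I\|_F^2$, and small linear tilts show that $K\ge2$.

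**Lemma 5.** *Let $|X|,|Y|\le1$ and $c>0$.*

*(a) $X$ is $20$-stable.*

*(b) $\mu$ has a decomposition of cost $\precsim c\log n$ in whose states $X$ is $1/c$-stable.*

*(c) Let $\eta^2\le\sigma_0\le1$. Then $\mu\times\nu$ is a finite mixture of products $\rho\times\rho'$, of cost $\mathbb E[\mathrm{KL}(\rho\|\mu)+\mathrm{KL}(\rho'\|\nu)]\precsim c\log^3n$, with the following property. If the covariances in a product satisfy $\sigma^2:=\operatorname{tr}\Sigma\Sigma'\ge\sigma_0^2$, then $\Sigma'^{1/2}X$ and $\Sigma^{1/2}Y$ are $(C\sigma^2\log^3n/c)$-stable in it.*

**Proof.** (a) Put $h=\|\sqrt\rho-\sqrt\mu\|_2$, so that $h^2\le\mathrm{KL}$ and $|a_\rho-a_\mu|\le2h$. The matrix with columns $\sqrt{\rho(x)}(X(x)-a_\rho)$ is a Gram factor of $\Sigma_\rho$. It is within $4h$, in Frobenius norm, of the corresponding matrix for $\mu$.

(b) Let $\Phi(\Sigma)=\operatorname{tr}(2\Sigma-\Sigma\log\Sigma)$, so that $0\le\Phi\precsim\log n$ on covariances of $X$. Choose a decomposition minimizing $\mathbb E[c\Phi(\Sigma_{\mu_\omega})+\mathrm{KL}(\mu_\omega\|\mu)]$. It exists by Carathéodory's theorem, and its cost is $\precsim c\log n$.

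Take a state with mean $a$ and covariance $\Sigma$, and split off an infinitesimal multiple of some $\rho\ll\mu_\omega$. Optimality gives
$$\frac{\mathrm{KL}(\rho\|\mu_\omega)}c\ge\operatorname{tr}(\Sigma_\rho\log\Sigma_\rho-\Sigma_\rho\log\Sigma-\Sigma_\rho+\Sigma)+(a_\rho-a)^T(I-\log\Sigma)(a_\rho-a).$$
Expand the trace in the two eigenbases and use $u\log(u/v)-u+v\ge(\sqrt u-\sqrt v)^2$. The right side is then at least $\|\Sigma_\rho^{1/2}-\Sigma^{1/2}\|_F^2+|a_\rho-a|^2$.

(c) Over mixtures of products, minimize the mean of $c\log(\Phi+\sigma_0^2)+\mathrm{KL}+\mathrm{KL}'$. Here $\Phi=\Phi(\Sigma'^{1/2}\Sigma\Sigma'^{1/2})$, which is symmetric in $\Sigma,\Sigma'$. Split one factor as in (b) and use concavity of the logarithm. This gives stability with constant $(\Phi+\sigma_0^2)/c\precsim\sigma^2\log^3n/c$. □

Next we state an approximate Stein identity. Let $X,Y$ be isotropic, with coordinates divided into at most $J+1$ blocks. Let $\Gamma_j\ge0$ be a nonzero diagonal matrix supported on block $j$, with $\|\Gamma_j\|\le b_j$ and $\sigma_j:=\|\Gamma_j\|_F\le1$. Put $z_j=\langle X,\Gamma_jY\rangle$.

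Suppose that the projections $X^j,Y^j$ on the first $j$ blocks are $K_j$-stable and $K'_j$-stable. Put $\mathcal K=\sum b_j^2K_j$ and $\mathcal K'=\sum b_j^2K_j'$. Define
$$\Psi_j(\rho)=2K_j\mathrm{KL}(\rho\|\mu)+\log\det\frac{I+\operatorname{Cov}_\rho X^j}2-\frac{\mathbb E_\rho|X^j|^2-\dim X^j}2,$$
and define $\Psi'_j(\rho')$ similarly. For $t\in\mathbb R^j$ put $w_i=z_i-t_i$ and
$$\mathcal J_j(\rho,\rho',t)=\sum_{i\le j}\Big[\mathbb E_{\rho\times\rho'}w_i^2-\sigma_i^2+\tau^{-2}b_i^2\big(\Psi_i(\rho)+\Psi_i'(\rho')\big)\Big].$$
This vanishes at $(\mu,\nu,0)$.

**Lemma 6.** *We have $0\le\Psi_i\le2K_i\mathrm{KL}$, and for small $\tau$ each summand of $\mathcal J_j$ is at least $-C\tau^2$.*

*Let $\phi\in C^1(\mathbb R^j)$ satisfy $|\phi|\le M(1+|w|^2)$ and $|\nabla\phi|\le M(1+|w|)$, and let $\tau\le\tau_0(M)$. Then $\mathcal J_j+\tau\mathbb E\phi(w)$ attains its minimum. At every minimizer $\mathcal J_j\precsim\tau$ and*
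$$\big|\mathbb E w_j\phi-\sigma_j^2\,\mathbb E\partial_j\phi\big|\precsim\sqrt\tau\,(1+\|\phi\|_2)+\tau^{-3}\sqrt{\mathcal K\mathcal K'}\,(\operatorname{tr}\Gamma_j+1/b_j),\tag4$$
*with constants depending also on $M$.*

The proof is in the Appendix. Below, $\tilde z=\langle X-\mathbb EX,Y-\mathbb EY\rangle$ and $\sigma^2=\mathbb E\tilde z^2$.

**Proposition 7.** *Let $|X|\le\sqrt n$ and $|Y|\le1$, with $X$ being $K$-stable and $Y$ being $K'$-stable. For every random variable $0\le r\le1$,*
$$\mathbb Er\tilde z^2\precsim\log^6n\cdot\big((\sigma^2+KK')\,\mathbb Er\big)^{1/9}\sigma^{16/9}+1/n.$$

**Proof.** First consider one block in the setting of Lemma 6, with $\sigma_1=1$ and diagonal entries in $[b/2,b]$. Put $h_0=b\sqrt{K_1K_1'}$. Take $\phi(w)=-h^2\chi(w/h)$, where $\chi$ is a smooth step from $0$ at $\frac12$ to $1$ at $1$.

Let $q=\mathbb E|\phi|$ at a minimizer. Comparison with $(\mu,\nu,0)$ gives $h^2\Pr(z_1\ge h)\le q+C\tau$. From (4),
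$$hq\precsim1+h\sqrt{\tau q}+\tau^{-3}h_0.$$
Take $\tau=((1+h_0)/h)^{1/4}$, or use Chebyshev's inequality if this is not small. Treating $-z_1$ in the same way, we get $h^2\Pr(|z_1|\ge h)\precsim((1+h_0)/h)^{1/4}$. Hence
$$\mathbb Erz_1^2\precsim h^2\mathbb Er+\big((1+h_0)/h\big)^{1/4}.$$
Optimizing in $h$ gives $\mathbb Erz_1^2\precsim((1+h_0^2)\mathbb Er)^{1/9}$.

In general, split the spectra of the two covariances into dyadic ranges $[\lambda,2\lambda)$ and $[\lambda',2\lambda')$. For each pair of ranges, whiten both vectors and split the singular values of the resulting bilinear form dyadically. Discarding values below $n^{-5}$ changes $\tilde z$ by $O(1/n)$ in $L^2$.

What remains is a sum of $O(\log^3n)$ orthogonal terms of the kind just treated. Their stability constants are $K/\lambda$ and $K'/\lambda'$, and $b\le2\sqrt{\lambda\lambda'}$. Rescale each term and apply Cauchy–Schwarz. □

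**Proposition 8.** *Let $|X|,|Y|\le1$, $z=\langle X,Y\rangle$ and $\eta\le\delta\le1$. Then $\mu\times\nu$ is a finite mixture of products, of cost $\precsim\sqrt nH^4\log^3n$, some of which are marked, such that*
$$\Pr(\text{marked},\,|z|\le\delta/n^2)\le o(1)\Pr(\text{marked})+Cn^{-2},\qquad\Pr(\text{unmarked},\,|z|\ge\delta)\le Cn^{-2}.$$

**Proof.** Apply Lemma 5(c) with $c=\sqrt nH^4$ and $\sigma_0=\delta/n$. In each product, $z-\tilde z$ is a function of $X$ plus a function of $Y$. Split both factors by rounding these functions to multiples of $\delta/n^2$. This costs $O(\log^3n)$. On each resulting *part*, $z=\tilde z+z_0+O(\delta/n^2)$ with $z_0$ constant.

If $\sigma<\sigma_0$, mark the parts with $|z_0|\ge\delta/2$. Both events in the statement then force $|\tilde z|\ge\delta/4$, which has probability at most $16/n^2$.

If $\sigma\ge\sigma_0$, mark all parts. It remains to show that $\Pr(|z|\le\delta/n^2)=o(1)$ in such a product. It suffices to consider a sequence of these products with $n\to\infty$, passing to subsequences freely.

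Normalize $\sigma=1$ and write $\tilde z$ in singular bases. Block $j\le J+1$ consists of the singular values in $(H^{-j},H^{1-j}]$, with $b_j=H^{1-j}$; empty blocks are omitted. The remaining singular values contribute variance at most $H^{-2}$. By Lemma 5(c), $\mathcal K,\mathcal K'\precsim H^2\log^3n/c$. Also $\operatorname{tr}\Gamma_j+1/b_j\precsim H\sqrt n$. With $\tau=1/\log n$, the right side of (4) is therefore $o(1)$ for uniformly bounded $\phi$.

*Claim.* Along any sequence of triples with $\mathcal J_j=O(\tau)$, the vector $(w_1,\dots,w_j)$ is asymptotically distributed as independent $G_i\sim N(0,\sigma_i^2)$.

We use induction on $j$. Fix a smooth compactly supported $\phi_0\ge0$ on $\mathbb R^{j-1}$, and a smooth cutoff $0\le\chi\le1$ equal to $1$ on $[-R,R]$. Put
$$\phi_\lambda(w)=\phi_0(w_1,\dots,w_{j-1})\,e^{\lambda w_j-\lambda^2\sigma_j^2/2}\,\chi(w_j-\lambda\sigma_j^2).$$
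Then $\partial_\lambda\phi_\lambda=w_j\phi_\lambda-\sigma_j^2\partial_j\phi_\lambda$. For fixed real $M$, the function
$$u(\lambda)=\min\big(\mathcal J_j/\tau+M\,\mathbb E\phi_\lambda\big)$$
is locally Lipschitz. Almost everywhere, $u'$ equals $M\,\mathbb E\partial_\lambda\phi_\lambda$ at a minimizer. By (4), $u(\lambda)=u(0)+o(1)$.

The induction hypothesis and Chebyshev's inequality give $u(0)\ge M\,\mathbb E\phi_0(G)-C'|M|/R^2-o(1)$, where $C'$ depends only on $\phi_0$. So any limit law of a sequence with $\mathcal J_j\le C_0\tau$ satisfies
$$M\big(\mathbb E\phi_\lambda-\mathbb E\phi_0(G)\big)\ge-C_0-C'|M|/R^2.$$
Let $M\to\pm\infty$, and then $R\to\infty$. We obtain $\mathbb E\phi_0e^{\lambda w_j}=e^{\lambda^2\sigma_j^2/2}\,\mathbb E\phi_0(G)$ for all real $\lambda$. This proves the claim.

Finally, evaluate $\mathcal J$ for all blocks on a random part, with $t=0$. Its mean is $\precsim\tau^{-2}(\mathcal K+\mathcal K')\log^3n=o(\tau)$, and it is always at least $-C\tau^2$. Hence $\mathcal J\le\tau$ on parts of total probability $1-o(1)$. On these parts $\sum z_j$ is asymptotically standard normal. Thus $\tilde z$ falls in the prescribed interval of length $O(1/n)$ with probability $o(1)$. □

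## 4 Upper bound

We return to the measures $\mu,\nu$ of Section 2.

### 4.1 Sparse sets

Let $\omega_0$ be the trivial decomposition of $\mu$. For $1\le j<J$, let $\omega_j$ be given by Lemma 5(b) with $c=H^j$. The vector $X=\sqrt n\,x$ is $(20n/H^j)$-stable in every state of $\omega_j$.

A state is *heavy* for $R\subset P$ if it gives $R$ mass more than $1/H$, and *light* otherwise. Call $R$ *sparse* if
$$\Pr(\omega_j\text{ is heavy})\le H^j/\sqrt n\qquad(0\le j<J).$$
In particular $\mu(R)\le1/H$. Put
$$M_R=\mathbb E_\mu[1_RXX^T]\preceq I,\qquad g=\sqrt nH^2,\qquad \kappa=H^{-1/10},\qquad k=\lfloor\sqrt nH^3\rfloor.$$

**Lemma 9.** *Let $(R,\theta)$ be a finitely supported random pair, with $R$ sparse and $|\theta|\le1$. Its law has a decomposition $\omega'$ of cost $\precsim g\log n$ such that $\tilde\theta=\theta-\mathbb E[\theta|\omega']$ satisfies $\mathbb E\,\tilde\theta^TM_R\tilde\theta\le\kappa$.*

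**Proof.** Use Lemma 5(b) to make $\theta$ $1/g$-stable. Draw the $\omega_j$ independently given $x$, and declare $\omega_J$ heavy. Then $1_R(x)\le\sum_{j<J}r_j$, where $r_j$ indicates that $x\in R$, $\omega_j$ is light and $\omega_{j+1}$ is heavy. We have
$$\mathbb E[r_j\mid\omega_j,R,\theta,\omega']\le1/H,\qquad\mathbb Er_j\le H^{j+1}/\sqrt n.$$

Write $X=a+\tilde X$, with $a=\mathbb E[X|\omega_j]$. The first inequality gives $\mathbb Er_j\langle a,\tilde\theta\rangle^2\le1/H$.

Apply Proposition 7 in each pair of states $(\omega_j,\omega')$, and then Hölder's inequality. Since $\mathbb E\sigma^2\le1$,
$$\mathbb Er_j\langle\tilde X,\tilde\theta\rangle^2\precsim\log^6n\Big(\frac1H+\frac{20n}{H^jg}\cdot\frac{H^{j+1}}{\sqrt n}\Big)^{1/9}+\frac1n=o(\kappa).$$
Sum over $j$. □

**Lemma 10.** *For every distribution on sparse sets $R$, there is a subspace $W$ of codimension at most $k$ such that, with probability at least $e^{-k}$, we have $\theta^TM_R\theta\le2\cdot10^{-4}|\theta|^2$ for all $\theta\in W$.*

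**Proof.** First, for each sparse $R$, the number $m$ of eigenvalues of $M_R$ above $2\kappa$ is $\precsim g\log n$. To see this, apply Lemma 9 to $\theta=m^{-1/2}\sum\pm e_i$, with random signs and the corresponding eigenvectors $e_i$. Subadditivity of information and Pinsker's inequality give $\mathbb E|\mathbb E[\theta|\omega']|^2\precsim g\log n/m$. On the other hand, Lemma 9 forces $\mathbb E|\tilde\theta|^2\le\frac12$.

We now build a set $R^*$ in rounds, starting from $\emptyset$ and conditioning on earlier rounds. Put $p=\lceil\log n\rceil$ and $M=M_{R\setminus R^*}$. Put $Q=M^{p-1}/\operatorname{tr}M^{p-1}$, or $Q=I/n$ if $M=0$.

Let $\theta=Q^{1/2}\xi$, where the coordinates of $\xi$ in an eigenbasis of $Q$ are independent and uniform on $n^{-2}\mathbb Z\cap[-1,1]$. Apply Lemma 9, and add to $R^*$ the set
$$O=\{x:\Pr(x\in R\mid\omega')\ge\sqrt\kappa\}.$$
Since $\mathbb E[M_{R\setminus O}|\omega']\preceq\sqrt\kappa I$, we get $\mathbb E\,\theta^TM_{R\setminus O}\theta\precsim\sqrt\kappa$.

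Marginals of a cube have bounded density. So for fixed $R$ and $x$, and for $t\ge1/n$, we have $\Pr(\langle X,\theta\rangle^2\le t^2X^TQX)\precsim t$. With $t=\kappa^{1/6}$, it follows that
$$\mathbb E\operatorname{tr}(QM_{R\setminus O})\precsim t+t^{-2}\sqrt\kappa\precsim\kappa^{1/6}.$$

The new matrix satisfies $M_{\rm new}\preceq M$ and $M_{\rm new}\preceq M_{R\setminus O}$. By Jensen's inequality in its eigenbasis, with probability $1-o(1)$,
$$\operatorname{tr}M_{\rm new}^p\le\operatorname{tr}(M^{p-1}M_{\rm new})\le\kappa^{1/7}\operatorname{tr}M^{p-1}.$$
While $\|M\|\ge10^{-4}$, Hölder's inequality gives $\operatorname{tr}M^{p-1}\precsim\operatorname{tr}M^p$. So after $O(1)$ rounds, $\|M\|<10^{-4}$ with probability $1-o(1)$.

Each $M_O$ is at most $\kappa^{-1/2}$ times an average of matrices $M_R$. By the first paragraph, $M_{R^*}\preceq o(1)I+M'$, with $M'\succeq0$ and $\operatorname{tr}M'\precsim\kappa^{-1/2}g\log n$. Thus $M_{R^*}\preceq10^{-4}I$ on a subspace $W$ of codimension at most $k$.

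The total cost is $\precsim g\log n$. Fix an outcome of the rounds with divergence $\precsim g\log n$ and conditional success probability at least $\frac12$, and apply (1). □

In the next lemma $\|v\|_T$ denotes the $\ell^2$ norm on $T\subset S$.

**Lemma 11.** *Let $W\subset V\subset\mathbb R^S$ be subspaces with $\dim V/W\le k$. Let $\mathcal R$ be a family of sets $R\subset S$ such that $\|w\|_R^2\le10^{-3}\|w\|_S^2$ for all $w\in W$. Then $\mathcal R$ splits into $\exp(Ck\log^4n)$ classes such that $\|v\|_{S\setminus R}\le\Lambda\|v\|_{S\setminus R'}$ for all $v\in V$ and all $R,R'$ in one class.*

**Proof.** Fix $R$ and work in $\ell^2(S')$, where $S'=S\setminus R$. Let $\Pi$ be the projection onto the orthogonal complement of $W$ in $V$. Put $\ell(T)=\sum_{x\in T}\|\Pi e_x\|^2\le k$, and let $u_x$ be the normalization of $\Pi e_x$.

Suppose that $T\subset S'$ is covered by two members of $\mathcal R$, and that $v\in V$ has $\|v\|_{S'\setminus T}\le\zeta$. Testing against unit vectors of $W$ gives $\|v-\Pi v\|\le0.045\|v\|+\zeta$. Expanding $\Pi(v1_T)$ and using Cauchy–Schwarz, we get
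$$\operatorname{dist}\big(v,\ \|v\|\sqrt{\ell(T)}\operatorname{conv}(\pm u_x)\big)\le0.045\|v\|+2\zeta.\tag5$$

Put $\eta_i=|S|^{-2-i}$ for $1\le i\le i_0=\lceil\log_2k\rceil+4$. Call a unit vector $v\in V$ *bad for $R'$* if $\|v\|_{S'\setminus R'}<\eta_{i_0}/2$. The sets $T_i(v)=\{|v|\ge\eta_i\}$ then lie in $R'$, and $\ell(T_1(v))\ge\frac12$ by (5). Hence there are $i<i_0$ and a power of two $j\ge\frac12$ such that
$$j/2<\ell(T_i(v))\le\ell(T_{i+1}(v))\le2j.$$

Consider all bad vectors with given $(i,j)$. The difference of any two satisfies (5) with $\ell(T)\le4j$ and $\zeta=2\eta_{i+1}\sqrt{|S|}$. Let $r\ge100\zeta$. By Maurey's lemma, those within distance $r$ of a given one are covered by $(2|S|)^{400j}$ balls of radius $r/2$, centered at such vectors. Iterating $O(\log^2n)$ times gives an $\eta_i/2$-net of size $\exp(Cj\log^3n)$.

If $v$ is bad for $R'$ and $v_0$ is its net point, then $T_i(v_0)\subset R'$. A point sampled proportionally to $\ell$ lies in $T_i(v_0)$ with probability at least $j/2k$. By a union bound, some set $T_R\subset S'$ of size $Ck\log^3n$ meets every $R'$ that has a bad vector.

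Classify the sets $R$ by $T_R$. If $T_R=T_{R'}$, then $T_R$ misses $R'$, so no vector is bad for $R'$. □

**Proposition 12.** *There is a list of $\exp(Ck\log^4n)$ ellipsoids $\mathcal E\subset\Lambda B$, each with at most $k$ semiaxes below $1$, with the following property. For every centered ellipsoid $\mathcal E_0$ with $P\setminus\mathcal E_0$ sparse, some listed $\mathcal E$ satisfies $\mathcal E\subset\Lambda\mathcal E_0$ and $\mu(\mathcal E_0\setminus\mathcal E)\le1/n$.*

**Proof.** The sets $R=P\setminus\mathcal E_0$ have at most $2^{|S|}$ traces on $S$. Apply Lemma 10 repeatedly to the uniform distribution on representatives of the uncovered traces. By the choice of $S$, this covers the traces by $O(|S|e^k)$ families as in Lemma 11, with $V$ the space of linear functions.

Put $Q_R=\sum_{x\in S\setminus R}xx^T$. This matrix is positive definite, and at least $I$ on $W$. Within each class, the ellipsoids $\mathcal E(Q_R)$ agree up to a factor $\Lambda$. List $\mathcal E=\Lambda\mathcal E(Q_R)$ for one representative of each class. For any $\mathcal E_0$ in that class, $S\cap\mathcal E_0\subset\mathcal E\subset\Lambda^2\sqrt{|S|}\,\mathcal E_0$. The measure bound follows from the choice of $S$. □

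### 4.2 A coordinate system adapted to $A$

For $Q\succ0$ put $\hat x_Q=Q^{-1/2}x/\max(1,\|x\|_Q)$. By (3), $\mu(A)\ge\varepsilon/2$ with probability $1-o(1)$. For such $A$, choose $Q_A\succ0$ with
$$Q_A=n^2\,\mathbb E_{\mu_A}\frac{xx^T}{\max(1,\|x\|_{Q_A}^2)}.$$
A solution exists by monotone iteration. The right side is increasing in the matrix and bounded by $n^2I$, and a small multiple of the matrix given by Forster's theorem for $A$ is a subsolution. Taking traces in $Q_A$-coordinates gives $\mu(A\setminus\mathcal E(Q_A))\le1/n$.

Let $t=t(A)\ge1$ be least such that $R_t=\{x:\|x\|_{Q_A}>t\}$ is sparse. Let $\mathcal E$ be the listed ellipsoid for $t\mathcal E(Q_A)$, and put
$$A^\circ=A\cap\mathcal E(Q_A)\cap\mathcal E.$$
If $\mu(A)<\varepsilon/2$, put $A^\circ=A$. Since $\mu(A\setminus A^\circ)\le2/n$, both (2) and (3) hold for $A^\circ$.

**Lemma 13.** *With probability $1-o(1)$, $t(A)\le n^3$.*

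**Proof.** Call $A$ *wide* if $t(A)>n^3$. Fix $j$, a state $\omega$ of $\omega_j$, and a listed $\mathcal E$. Let $\rho'$ be $\nu$ conditioned on the event that $A$ is wide, its ellipsoid is $\mathcal E$, and $\omega$ is heavy for $R_{t/2}$. Let $q$ be the probability of this event.

Draw $x\sim\mu_\omega$, $A\sim\rho'$ and uniform $\xi\in\{\pm1\}^n$. Put
$$z=\frac{\langle Q_A^{-1/2}x,\xi\rangle}{\Lambda t\sqrt n},\qquad\delta=\frac1{4\Lambda\sqrt n},$$
with $\Lambda$ as in Proposition 12. For $x\in\mathcal E$, this is an inner product of two vectors of norm at most $1$, in the coordinates of $\mathcal E$. On $A^\circ$ we have $|z|\le\delta/n^2$. By the Paley–Zygmund inequality, $\Pr(|z|\ge\delta)\ge3/(16H)$.

Split off the piece $x\notin\mathcal E$, which misses $A^\circ$, and mark it. Apply Proposition 8 to the rest. The marked pieces have total mass $m\ge3/(16H)-Cn^{-2}$, and they contribute at most $o(m)+Cn^{-2}$ to $\Pr(x\in A^\circ)$. Apply (2) to the unmarked pieces and use the chain rule. We obtain
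$$\alpha-\mathbb E_{\rho'}\mu_\omega(A^\circ)\ge\frac\varepsilon{10H}-\frac Cs\Big(\mathrm{KL}(\mu_\omega\|\mu)+\log\frac1q\Big).$$

Multiply by $q$, sum over $\mathcal E$, and average over $\omega$. The logarithm of the size of the list is $o(s/H)$. So (3) gives
$$\Pr(A\text{ is wide, }\omega_j\text{ is heavy for }R_{t/2})\precsim H^{j+1}\log n/s.$$
For wide $A$ the set $R_{t/2}$ is not sparse, so for some $j$ the probability over $\omega_j$ exceeds $H^j/\sqrt n$. Hence $\Pr(A\text{ is wide})\precsim\sqrt nH\log n/s=o(1)$. □

**Proposition 14.** *There is a list $\mathcal Q$ of $\exp(Ck\log^4n)$ matrices $0\prec Q\preceq\Lambda I$, each with at most $k$ eigenvalues below $1$. With probability $1-o(1)$, some $Q\in\mathcal Q$ satisfies*
$$A^\circ\subset\mathcal E(Q),\qquad\mathbb E_\mu[1_A\hat x_Q\hat x_Q^T]\succeq I/\Lambda.$$

**Proof.** Suppose $t(A)\le n^3$, and write $\mathcal E=\mathcal E(Q')$. In $Q_A$-coordinates all semiaxes of $\mathcal E$ are at most $\Lambda$, and all but $k$ are at least $1/n$.

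The vectors $\hat x_{Q_A}$, $x\in S$, have empirical second moment at least $n^{-3}I$. Choose $k$ of them whose projections on the span of the $k$ shortest axes have maximal volume. Every projected sample vector is a combination of these with coefficients at most $1$ in absolute value. So, for suitable $\lambda_i\in[0,1]$, the matrix
$$Q_\lambda=Q'+\sum_{i\le k}\lambda_ix_ix_i^T$$
is within a factor $\Lambda$ of $Q_A$. It therefore satisfies both conclusions.

It remains to discretize $\lambda$ for fixed $Q'$ and $x_i$. The kernels $\langle\hat x_{Q_\lambda},\hat x'_{Q_\lambda}\rangle$ are bounded by $1$. By Cramer's rule, their subgraphs are defined by $O(1)$ inequalities of degree $O(n)$ in $\lambda$. Hence they have a $1/(2\Lambda)$-net in $L^2(\mu\times\mu)$ of size $\Lambda^{O(k\log n)}$.

On $L^2(A,\mu)$, the $n$-th eigenvalue of such a kernel is the least eigenvalue of $\mathbb E[1_A\hat x_{Q_\lambda}\hat x_{Q_\lambda}^T]$. By Weyl's inequality, it changes by at most $1/(2\Lambda)$ on passing to the net. □

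### 4.3 Approximating the hull in the original coordinates

In this subsection we write $A$ for $A^\circ$. Of its properties we use only (3). Define the convex set
$$\mathcal C=\{\mathbb E_\mu[fx]:0\le f\le e^{2s}1_A,\ \mathbb E_\mu f\le1\}.$$

**Proposition 15.** *There is a probability measure $\mathcal L$, independent of $A$, such that with probability at least $\frac12$,*
$$\mathcal L(\mathcal C+v+\eta^4B)\ge e^{-s}\qquad\text{for all }|v|\le\eta^2.$$

Let $\Theta=n^C$ and $g_1=\sqrt nH^6$. A *step* from $Q$ to $Q'\succeq Q$ consists of a law $\mathcal L$ and laws $\mathcal L_A$ with $\mathbb E\,\mathrm{KL}(\mathcal L_A\|\mathcal L)\le g_1$, with the following property. With probability at least $1-\log^{-2}n$ over $A$ and $y\sim\mathcal L_A$, there are a point $y^*$ and a symmetric convex set $Z$ such that:

1. $y^*+Z\subset\Theta\mathcal C$;
2. $\|y-y^*\|_Q\le\Theta$;
3. $|\theta|_{Q'}\le\Theta(h_Z(\theta)+|\theta|_Q)$ on a subspace of codimension at most $g_1$.

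The matrices $Q,Q'$ do not depend on $A$. Multiplying $Q$ by $2n$ is a trivial step.

**Lemma 16.** *There is a chain of $T\precsim\log n$ steps from $Q_0=\eta^2I$ to a matrix $Q_T\preceq\eta^{-1}I$ with $O(\sqrt n)$ eigenvalues below $1/(2n)$.*

**Proof of Proposition 15.** Let $\lambda=(n\Theta)^{-2}$. Combine the steps with weights $\lambda^t$:
$$y=\sum\lambda^ty_t,\quad y^*=\sum\lambda^ty_t^*,\quad Z=\sum\lambda^tZ_t,\quad Q_*=\sum_{t=0}^T\lambda^{2t}Q_t.$$
With probability $1-o(1)$ all steps succeed. Then $y^*+Z\subset\mathcal C$ and $\|y-y^*\|_{Q_*}\le\varsigma:=T\lambda\Theta$.

Put $\Sigma(\theta)=\sum_{t\ge0}\lambda^t|\theta|_{Q_t}$. On a subspace of codimension $\precsim g_1\log n$, condition 3 and the spectrum of $Q_T$ give
$$\Sigma(\theta)\le\eta|\theta|+\Theta h_Z(\theta)+\Theta\lambda\Sigma(\theta),\qquad\eta|\theta|\le\tfrac14\lambda^T|\theta|_{Q_T}.$$
Thus $|\theta|_{Q_*}\le2\Theta h_Z(\theta)$ there. So in $Q_*$-coordinates, all but $m\precsim g_1\log n$ semiaxes of the John ellipsoid of $Z$ are at least $1/(2\Theta\sqrt n)$.

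By Markov's inequality and (1), for at least half of the sets $A$, the $A$-independent law of $y$ produces a point with such $y^*,Z$ with probability at least $e^{-Cg_1\log n}$.

Add Gaussian noise of covariance $\varsigma^2Q_*$, and consider $y+\text{noise}-v-y^*$ in $Q_*$-coordinates. Its component along the long axes lies in the John ellipsoid with probability at least $\frac34$. Independently, its component along the $m$ short axes has norm at most $\eta^5$ with probability at least $e^{-5}\eta^{6m}$. Since $Q_*\preceq\eta^{-2}I$, the proposition follows. □

**Proof of Lemma 16.** We maintain $Q$, a set of *inactive* points contained in $\mathcal E(Q)$, and a partition of the other points of $P$ into *cells* of $Q$-diameter at most $3$. Initially all points are singleton cells. The *level* of a cell is the least $j\in[1,J]$ such that its measure is at least $e^{-H^j}$. It is $J+1$ if there is no such $j$.

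*Stages.* Let $V$ be the span of the eigenvectors of $Q$ with eigenvalue below $1/(2n)$, and let $D=\dim V$. Since $\mathbb Exx^T=I/n$, the active points have measure at least $D/(2n)$. We stop when their measure is at most $(J+1)/\sqrt n$.

Otherwise, choose the level $j$ with the largest total measure $p$. Then $p\ge n^{-1/2}$ and $D\precsim pn$. Put
$$c=\min(H^j,p\sqrt n)\ge1,\qquad c'=c/H^2,$$
and multiply $Q$ by $2n$. All points are now within $Q$-distance $1$ of $V$.

During the stage, cells of level $j$ are arranged in *groups*. Each group lies within $Q$-distance $1$ of a subspace of $V$ of dimension at most $\varphi$, and has measure at least $\exp(-C(c'+1)\log^3n)$. Initially there is one group, and $\varphi=D$.

While $\varphi\ge\max(1,c')$, we make the step described below. It replaces $\varphi$ by $\lfloor\varphi/H\rfloor$ and drops an $o(1)$ fraction of the measure from the groups. Dropped cells keep their level. There are $O(1)$ such steps in a stage.

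If $c'<1$, we end with $\varphi=0$, and the groups become inactive. Otherwise, cut each group into at most $\eta^{-2c'}$ new cells of diameter at most $3$. All but an $o(1)$ fraction of the measure lies in new cells of measure at least $e^{-c/H}$, which have level below $j$. The remaining new cells we return to their old cells' parts, as follows: the cutting is done along the old cells, which we assign by a representative point, and we multiply $Q$ by a constant to restore the diameter bound; old cells falling in small new cells are left unchanged.

Thus each stage reduces $\sum_{x\text{ active}}\mu(x)2^{\text{level}(x)}$ by a constant factor, and there are $O(\log n)$ stages. Each step will satisfy $Q'\preceq n^C(Q+I)$, which gives $Q_T\preceq\eta^{-1}I$.

*Clusters.* Work in $Q$-coordinates. For each cell $u$, choose a point $v_u$ of its group's subspace, within distance $4$ of all points of $u$. For a set $U$ of cells in one group, let $\mathcal E(M_U)$ be the ellipsoid of least volume in that subspace containing the unit ball and all $v_u$, $u\in U$. Let $\Phi(U)\le2\varphi\log^3n$ be the logarithm of its volume relative to the ball.

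Put $\varkappa=\varphi/c'\ge1$. From each group, repeatedly remove a set $U$ of remaining cells minimizing $\Phi(U)+\varkappa\log(1/\mu(U))$, until at most a $1/n$ fraction is left. These *clusters* have measure at least $e^{-2c'\log^3n}/n$ times that of the group. They also satisfy
$$\Phi(U')\ge\Phi(U)-\varkappa\log(1/\mu_U(U'))\qquad(U'\subset U).\tag6$$

*The new matrix.* Let $U$ be a random cluster, chosen proportionally to $\mu$, and put $r=\lceil DH^2/\varphi\rceil$. The parallel sum $M:Q=M-M(M+Q)^{-1}M$ is increasing in $Q$ and bounded by $M$. Monotone iteration therefore gives a solution of
$$Q^*=Q+r\,\mathbb E(M_U:Q^*).$$
In $Q^*$-coordinates, put $F_U=M_U(M_U+I)^{-1}$. Then $r\,\mathbb EF_U=I-Q$ has trace at most $D$.

By Markov's inequality, for all but a $2/H$ fraction of clusters, $M_U$ has at most $\varphi/H$ eigenvalues above $1$. These clusters are the new groups, and $Q'=25Q^*$.

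*Good clusters.* Call $U$ *good* if $\mu_U(A)\ge\alpha/2$. By (3), the probability that $U$ is not good has mean $\precsim c\log^3n/(sp)\le\log^3n/H^7$. For the exceptional $A$ where it exceeds $\frac12$, put $\mathcal L_A=\mathcal L$.

Let $\pi_U=\mu_U(A)/\alpha$ and $\Delta=r\,\mathbb E_U(\pi_U-1)F_U$. Consider the channel that sends $x\in U$ to a cluster $U'$ with probability $\Pr(U')\,r\operatorname{tr}(F_UF_{U'})/\varphi$, and otherwise to a dummy symbol. These probabilities sum to at most $1$, and the resulting decomposition costs at most $\log2r$. Hence (3) gives
$$\mathbb E\|\Delta\|_F^2\precsim r^2\,\mathbb E_{A,U'}\big|\mathbb E_U(\pi_U-1)\operatorname{tr}(F_UF_{U'})\big|\precsim\frac{r\varphi\log n}{ps}\precsim\sqrt n.$$
Outside $64\|\Delta\|_F^2$ directions we have $\Delta\succeq-I/8$. Also, since $\pi_U\le\frac12+\alpha^{-1}1_{\rm good}$,
$$r\,\mathbb E[F_U\mid\text{good}]\succeq\alpha\big(\tfrac12(I-Q)+\Delta\big).$$

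Draw $r'=\lceil Cr\log n\rceil$ independent good clusters $U_i$. By the matrix Bernstein inequality, with probability at least $1-1/n$,
$$|\theta|_{Q^*}^2\precsim|\theta|_Q^2+\sum_i|\theta|_{M_{U_i}}^2\tag7$$
on a subspace of codimension at most $64\|\Delta\|_F^2$.

For a good $U$, let $\pi$ and $\pi'$ be the laws of the cell under $\mu_U$ and $\mu_{U\cap A}$. Put $\delta_U=\|\pi'-\pi\|_1$. Then $\pi'\le(2/\alpha)\pi$, so $\mathrm{KL}(\pi'\|\pi)\precsim\delta_U$. Moreover,
$$\mathbb E[\delta_U1_{\rm good}]\precsim c/(p\sqrt n).$$
This follows from (3) if $c=H^j$, and is trivial if $c=p\sqrt n$.

Put $a=\lceil\varkappa H\rceil$. Apply Lemma 17 below to each $U_i$ and add the results. By (7), this gives conditions 1–3. The law $\mathcal L$ draws the clusters without conditioning on being good. The mean divergence and the mean codimension are both at most a constant times
$$r'a\frac c{p\sqrt n}+\frac{r'\varphi\log^4n}s+\sqrt n\precsim\sqrt nH^5\log n.$$
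Markov's inequality completes the step. □

**Lemma 17.** *Let $U$ be a good cluster. There is a random $y$ whose law has divergence $\precsim a\delta_U+\varphi\log^4n/s$ from a law independent of $A$, with the following property. With probability at least $1-n^{-4}$, there are $y^*,Z$ satisfying conditions 1 and 2, and*
$$|\theta|_{M_U}\le\Theta(h_Z(\theta)+|\theta|_Q)$$
*on a subspace of codimension $\precsim\varkappa\delta_U$.*

**Proof.** Work in $Q$-coordinates, and let $x_u$ be the barycenter of $u\cap A$. We construct symmetric convex sets $Z_l$ and subspaces $V_l$, of dimension $m_l\le\varphi$, such that
$$\mathcal E(M_U)\subset n^{14}(Z_l+B)+V_l.\tag8$$
Start with $Z_0=\{0\}$ and with $V_0$ the subspace of the group.

In round $l$, draw $a$ independent cells $u_i$ from $\pi'$. By (8), the possible sums $\sum v_{u_i}$ are covered by $\eta^{-3m_{l-1}}$ translates of $n^C(Z_{l-1}+B)$. Classify the tuples accordingly, and put $L=3m_{l-1}\log^3n+5\log n$.

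In each class, repeat the following while the remaining tuples have probability at least $e^{-L}$. Choose an assignment to a set $I$ of coordinates that maximizes $e^{-s|I|}$ times the probability of the corresponding section. Remove the tuples extending this assignment, as one part.

With probability at least $1-n^{-5}$, our tuple lies in a part. By maximality, $|I|\le L/s\le a/2$, and the section has probability at least $e^{-L}$. Again by maximality, each free marginal is at most $e^s\pi'$. So the average $\rho$ of the free marginals satisfies
$$\rho\le e^s\pi',\qquad\mathrm{KL}(\rho\|\pi')\le2L/a.$$
Put
$$y_l=\sum_{i\notin I}v_{u_i},\qquad y_l^*=(a-|I|)\,\mathbb E_\rho x_u,\qquad Z_l=\{\mathbb E_\rho[f(u)x_u]:|f|\le1\}.$$
By convexity, $y_l-y_l^*\in n^C(Z_{l-1}+B)$. Since $\mu(U\cap A)\ge e^{-s}$, we also have $y_l^*+Z_l\subset2a\mathcal C$.

Let $\mathcal E_1$ be the John ellipsoid of $Z_l+B$. Since $h_{Z_l}(\theta)=\mathbb E_\rho|\langle x_u,\theta\rangle|$, the mean $\mathcal E_1$-norm of $x_u$ is at most $n^{3/2}$. Thus $\mathcal E'=n^{13}\mathcal E_1$ contains $B$, and contains $v_u$ for a set $U'$ of cells with $\rho(U')\ge1-n^{-10}$.

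By (1), $\log(1/\pi'(U'))\precsim L/a+n^{-9}$. Since $\pi\ge\alpha\pi'/2$ and $\|\pi-\pi'\|_1=\delta_U$, it follows that
$$\log(1/\pi(U'))\precsim\delta_U+L/a+n^{-9}.$$

Inside the subspace of the group, use the coordinates of $\mathcal E(M_U)$. Let $V_l$ be the span of the $m_l$ axes of $\mathcal E'$ shorter than $1/n$. Then (8) holds. Mix the quadratic forms of $\mathcal E(M_U)$ and $\mathcal E'$ with weights $1-1/n$ and $1/n$. The resulting ellipsoid shows that $\Phi(U')\le\Phi(U)-m_l$. By (6),
$$m_l\precsim\varkappa\delta_U+(m_{l-1}+1)\log^3n/H.$$
After $2J+1$ rounds, $m_l\le C\varkappa\delta_U+o(1)$. As $m_l$ is an integer, $m_l\precsim\varkappa\delta_U$.

Take $y=\sum\lambda_0^ly_l$, where $\lambda_0=n^{-C}$ is small enough. The error of round $l$ is then absorbed by $\lambda_0^{l-1}Z_{l-1}$, up to a vector of norm $n^C$. Move $\sum\lambda_0^ly_l^*$ accordingly to obtain $y^*$, and let $Z$ be the last scaled $Z_l$. The dual form of (8) is the required inequality.

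For the reference law, draw the cells from $\pi$, and each $I$ uniformly among the sets of size at most $4\varphi\log^3n/s$. The chain rule gives the stated divergence. □

### 4.4 Combining the two systems

**Proof of Proposition 2.** With probability at least $\frac14$, the set $A$ satisfies the conclusions of both Propositions 14 and 15. Fix such an $A$ and its matrix $Q$, and put
$$\hat{\mathcal C}=\{\mathbb E_\mu[f\hat x_Q]:0\le f\le e^{2s}1_A,\ \mathbb E_\mu f\le1\}\subset B.$$
This set contains $Q^{-1/2}\mathcal C$. Taking $f=1_A(1+\langle v,\hat x_Q\rangle)/2$ with $|v|\le1$ shows that it also contains a ball of radius $1/\Lambda$, with some center $\hat c$.

Let $\Pi$ be the projection onto the eigenspaces of $Q$ with eigenvalue at least $1$. Draw $y\sim\mathcal L$, and draw $u$ uniformly from the ball of radius $2$ in $\ker\Pi$. Put
$$\hat y=\Pi Q^{-1/2}y+u.$$
Use Proposition 15 with $v=\eta^3Q^{1/2}\hat c$. With probability at least $e^{-s}$, the point $y$ is within $\eta^4$ of $y_0+v$ for some $y_0\in\mathcal C$.

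Since $\dim\ker\Pi\le k$, with conditional probability at least $\eta^{4k}$ the point $\hat y$ is within $\eta^3/(2\Lambda)$ of $Q^{-1/2}y_0+\eta^3\hat c$. In that case $\hat y+\eta^4B\subset2\hat{\mathcal C}$. For every unit $\theta$ with $\langle\theta,\hat y\rangle\ge0$, we get
$$\eta^4\le2h_{\hat{\mathcal C}}(\theta)\le2e^{2s}\mu\big(A\cap\{\langle\theta,\hat x_Q\rangle>0\}\big).$$
The vector $Q^{1/2}\hat y$ is interior to the cone spanned by $A$, so it represents a point of $\mathbb R^d$. Every closed halfspace containing that point contains at least $e^{-3s}|P|$ points of $A$.

Choosing $Q$ uniformly from $\mathcal Q$ makes the whole experiment independent of $A$. It succeeds with probability at least $e^{-Cs}$. Fix its best outcome, and recall that $|P|\ge e^{-s}|P_0|$ and $\nu_0(\mathcal A)\ge e^{-s}$. □

## 5 Lower bound

For $\varepsilon\le\frac1{50}$, the exponent $\frac12$ follows from [18]. To cover all $\varepsilon<1$, we adapt the disjointness example of Babai, Frankl and Simon [3].

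Let $m=\lfloor\sqrt d\rfloor$, $\delta=(1-\varepsilon)/2$ and $\ell=\lfloor\delta d/m\rfloor$. Let $P_0$ consist of the indicator vectors of the $m$-subsets of $[d]$. Suppose that a set $\mathcal N\subset\mathbb R^d$ has fewer than $\min(2^\ell,\delta2^m)$ points.

By a random choice, some $I\subset[d]$ with $|I|\le\ell$ meets the support of every point of $\mathcal N$ whose support is larger than $d/2$. Let $A$ consist of the $m$-sets that avoid $I$ and are not contained in the support of any of the other points of $\mathcal N$. Its density is at least $1-\ell m/d-|\mathcal N|2^{-m}\ge\varepsilon$.

The support of any point of $\operatorname{conv}A$ avoids $I$ and contains a member of $A$. So $\operatorname{conv}A$ misses $\mathcal N$. This completes the proof of Theorem 1. □

## 6 Final remarks

The proof does not determine the factor $d^{o(1)}$ in the exponent. Because Proposition 8 uses a limiting argument, it also gives no explicit $d_0(\varepsilon,\gamma)$. In particular, it says nothing about fixed $d$ and $\varepsilon\to0$. Theorem 1 and the lower bound of [5] suggest a common statement for both regimes.

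**Conjecture.** $N(d,\varepsilon)\le(2/\varepsilon)^{d^{1/2+o(1)}}$ as $d\to\infty$, uniformly in $\varepsilon$.

## Appendix

**Proof of Lemma 6.** Fix a block index $j$, and let $\Sigma=\operatorname{Cov}_\rho X^j$. Put
$$\hat\Sigma=(I+\Sigma)/2,\qquad E=\Sigma^{1/2}-I,\qquad \xi=\hat\Sigma^{-1/2}(X^j-\mathbb E_\rho X^j).$$
Then $\operatorname{Cov}\xi\preceq2I$. Primes denote the same objects for $Y$.

*Lower bounds.* If $\lambda\ge0$ and $\hat\lambda=(1+\lambda)/2$, then $0\le\hat\lambda-1-\log\hat\lambda\le(\sqrt\lambda-1)^2$. Stability therefore gives
$$\|E\|_F^2\le K_j\mathrm{KL}\le\Psi_j\le2K_j\mathrm{KL}.$$

Let $\tilde z_j$ be $z_j$ with both vectors recentered, and put $z^*=\langle\xi,\Gamma_j\xi'\rangle$. In whitened coordinates, these have matrices
$$\mathsf S=\Sigma^{1/2}\Gamma_j\Sigma'^{1/2},\qquad\mathsf S^*=\Sigma^{1/2}\hat\Sigma^{-1/2}\Gamma_j\hat\Sigma'^{-1/2}\Sigma'^{1/2}.$$
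With $u=b_j^2(\Psi_j+\Psi_j')$, we have $\|\mathsf S^*-\Gamma_j\|_F\precsim\sqrt u$. Expanding $\mathsf S-\Gamma_j=E\Gamma_j+\Gamma_jE'+E\Gamma_jE'$ gives $|\langle\Gamma_j,\mathsf S-\Gamma_j\rangle|\precsim\sqrt u+u$.

The function $w_j-\tilde z_j$ is orthogonal to both $\tilde z_j$ and $z^*$. Hence, for small $\tau$, the $j$-th summand of $\mathcal J_j$ is at least
$$\tfrac12\mathbb E(w_j-z^*)^2+\tfrac12\tau^{-2}u-C\tau^2.$$
Also $\mathbb E|w|^2\le C+\mathcal J_j$. So a minimizer exists, and comparison with $(\mu,\nu,0)$ gives $\mathcal J_j\precsim\tau$ there. Consequently, at a minimizer,
$$\mathbb E(w_j-z^*)^2\precsim\tau,\qquad b_i^2(\Psi_i+\Psi_i')\precsim\tau^3\quad(i\le j),\qquad\mathbb E|w|^2\precsim1.\tag9$$

It follows that $\mathbb E\tilde z_jz^*=\sigma_j^2+O(\sqrt\tau)$. For $i<j$, (9) gives $\|\Gamma_iE\|_F\precsim1$. Since $\Gamma_i\Gamma_j=0$,
$$\mathbb E\tilde z_iz^*=\operatorname{tr}(\Gamma_iE\Gamma_jE')+O(\sqrt\tau)=O(\sqrt\tau).$$

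*Optimality conditions.* Varying $t_i$ gives $2\mathbb Ew_i=-\tau\,\mathbb E\partial_i\phi$.

Now perturb $\rho$ to $(1+hf)\rho$, with $\mathbb E_\rho f=0$. The second derivative of $\Psi_i$ at $h=0$ is at most $2K_i\mathbb Ef^2$. For $i=j$ it is at most $2K_j\mathbb Ef^2-\frac14\|\mathbb Ef\xi\xi^T\|_F^2$.

Put $F=|w|^2+\tau\phi(w)$. Its mean is bilinear in $(\rho,\rho')$. Perturbing both measures, nonnegativity of the Hessian gives, for centered $f,f'$,
$$\|\mathbb Ef\xi\xi^T\|_F^2\le\frac{8\mathcal K}{b_j^2}\,\mathbb Ef^2,\qquad|\mathbb EFff'|\le2\tau^{-2}\sqrt{\mathcal K\mathcal K'}\,\|f\|_2\|f'\|_2.\tag{10}$$
The first inequality also holds with primes. Summing the second over the coordinates of $\xi,\xi'$ gives
$$|\mathbb EFz^*|\le4\tau^{-2}\sqrt{\mathcal K\mathcal K'}\operatorname{tr}\Gamma_j.\tag{11}$$

*The quadratic terms.* For $i\le j$, write $w_i=\tilde z_i+p+q+\mathbb Ew_i$. Here $p$ and $q$ are centered functions of $X$ and $Y$ respectively, with $L^2$ norms $O(1)$. We have $\tilde z_i=\langle\xi,N\xi'\rangle$ with $N=\hat\Sigma^{1/2}\Gamma_i\hat\Sigma'^{1/2}$, and $\|N\|_F\precsim1$ by (9).

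Let $T_l=\mathbb E\xi_l\xi\xi^T$. By the symmetry of the third moment tensor and (10),
$$v^T\sum_lT_l^2\,v=\|\mathbb E\langle v,\xi\rangle\xi\xi^T\|_F^2\le16\mathcal K|v|^2/b_j^2.$$
Cauchy–Schwarz then gives
$$|\mathbb E\tilde z_i^2z^*|=\Big|\sum_l(\Gamma_j)_{ll}\langle T_lN,NT_l'\rangle\Big|\precsim\sqrt{\mathcal K\mathcal K'}/b_j.$$
Next, (10) gives $|\mathbb Ep\tilde z_iz^*|\precsim\sqrt{\mathcal K}$ and $|\mathbb Eq\tilde z_iz^*|\precsim\sqrt{\mathcal K'}$. Directly, $|\mathbb Epqz^*|\precsim b_j$. Terms depending on only one variable are orthogonal to $z^*$. Since $\mathcal K,\mathcal K'\ge b_j^2$,
$$\mathbb Ew_i^2z^*=2\,\mathbb Ew_i\cdot\mathbb E\tilde z_iz^*+O\big(\sqrt{\mathcal K\mathcal K'}/b_j\big).$$

Insert this and $2\mathbb Ew_i=-\tau\,\mathbb E\partial_i\phi$ into (11), and divide by $\tau$. Finally, replace $\mathbb E\phi z^*$ by $\mathbb E\phi w_j$ using (9). This yields (4). □
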